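\documentclass[11pt,reqno,letterpaper]{amsart}

\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,mathtools}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\m}{\mathfrak m}
\newcommand{\one}{\mathbf 1}
\newcommand{\pl}{\lambda^{O(1)}}
\newcommand{\res}{\operatorname{res}}
\newcommand{\cH}{\mathcal H}
\newcommand{\cE}{\mathcal E}
\newcommand{\cR}{\mathcal R}

\title[Dimension reduction in $L_p$]
{A Cube-Root Exponent for Dimension Reduction in $L_p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Johnson and Lindenstrauss asked what remains of their dimension reduction lemma outside Hilbert space. We show that, for every $1<p<\infty$, every $n$-point subset of $L_p$ embeds with distortion $1+\varepsilon$ into $\ell_p^k$ with
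\[
 k\leq\exp\left(O_{p,\varepsilon}\big((\log n)^{1/3}\big)\right).
\]
More precisely, the exponent $1/3$ may be replaced by any number larger than $a/(1+a)$, where $a=|1/p-1/2|$. The best previous exponent tends to $1$ as $p\to1$ and as $p\to\infty$. The main tool is a Lipschitz truncation theorem that holds on every finite metric space.
\end{abstract}

\maketitle

\section{Introduction}

Given $1\leq p\leq\infty$, $n\geq2$ and $0<\varepsilon<1/2$, let $k_p(n,\varepsilon)$ be the least $k$ such that every $n$-point set $X\subseteq L_p$ admits a map $f:X\to\ell_p^k$ with distortion at most $1+\varepsilon$. That is, for some $s>0$,
\[
 s\|x-y\|_p\leq\|f(x)-f(y)\|_p\leq(1+\varepsilon)s\|x-y\|_p
 \qquad(x,y\in X).
\]

For $p=2$ the order of this quantity is now known. The Johnson--Lindenstrauss lemma \cite{JL} gives $O(\varepsilon^{-2}\log n)$. The lower bounds of Larsen--Nelson \cite{LN} and Alon--Klartag \cite{AK}, together with the recent upper bound of Jain \cite{Jain}, give
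\[
 k_2(n,\varepsilon)\asymp\min\{n,\varepsilon^{-2}\log(2+\varepsilon^2n)\}.
\]

The question for other spaces already appears as Problem~3 of \cite{JL}; see also \cite[Question~13]{Naor}. Ball \cite{Ball} showed that $\binom n2$ coordinates suffice for an isometric embedding, and Schechtman \cite{Sch} obtained $O_{p,\varepsilon}(n)$ for $p<2$. Linear maps need dimension proportional to $n$ whenever $p\neq2$ \cite{LMN}. For $p=1$ even nonlinear maps need polynomial dimension, by a theorem of Brinkman and Charikar \cite{BC}. For $p>2$, Naor and Ren \cite{NR} proved a lower bound of order $(\log n/(\log\log n)^2)^{p/2}$ for arbitrarily large $n$.

A subpolynomial upper bound for all $1<p<\infty$, $p\neq2$, was found only recently, by OpenAI \cite{OAI}:
\[
 \log k_p(n,\varepsilon)\lesssim_{p,\varepsilon}
 \begin{cases}
 (\log n)^{2-p},&1<p<2,\\
 (\log n)^{1-2/p},&2<p<\infty.
 \end{cases}
\]
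At both ends of the range the exponent tends to the trivial value $1$. We show that this degeneration is not a feature of the problem. Put
\[
 a=\left|\frac1p-\frac12\right|,
 \qquad
 \gamma(p)=\frac a{1+a}=
 \begin{cases}
 (2-p)/(2+p),&1<p\leq2,\\
 (p-2)/(3p-2),&2\leq p<\infty.
 \end{cases}
\]

\begin{theorem}\label{thm:main}
Let $1<p<\infty$ and $\gamma>\gamma(p)$. There is $C=C(p,\gamma)$ such that, for all $n\geq2$ and $0<\varepsilon<1/2$,
\[
 k_p(n,\varepsilon)\leq\exp\big(C\varepsilon^{-p}(\log n)^{\gamma}\big).
\]
In particular, one may take $\gamma=1/3$ for every $p$.
\end{theorem}

\paragraph{\bf Remark.}
(i) For every $p\neq2$, $\gamma(p)$ is less than half the exponent of \cite{OAI}. For example, that exponent equals $1/2$ at $p=3/2$ and at $p=4$, whereas $\gamma(3/2)=1/7$ and $\gamma(4)=1/5$.

\smallskip

(ii) The number $a$ is the natural exponent of the linear theory: by Lewis's theorem \cite{Lewis}, a $k$-dimensional subspace of $L_p$ is $k^a$-isomorphic to Hilbert space and is $k^a$-complemented. Our exponent is strictly smaller than $a$. The gain is nonlinear. It comes from dividing the available volume among the scales of the metric.

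\smallskip

(iii) We do not prove a matching lower bound, so the true order of $k_p(n,\varepsilon)$ for $p\neq2$ is not determined here. The theorem says nothing about $p=1$, and we have not optimized the dependence on $\varepsilon$.

\subsection{Lipschitz truncation}

Let $(X,d)$ be an $n$-point metric space and write $\lambda=\log n$. Orient the complete graph on $X$ arbitrarily. For $F:X\to\R$ and an edge $e=(x,y)$, set
\[
 \nabla F(e)=\frac{F(x)-F(y)}{d(x,y)}.
\]
An \emph{ensemble} is a bounded measurable map from a finite measure space $(\Omega,\m)$ to $\R^X$. Thus $F(x)$ and $\nabla F(e)$ are functions on $\Omega$. Norms $\|\cdot\|_r$ are taken in $L_r(\m)$, and \emph{a statement in which the edge is not displayed is asserted for every edge}.

Deleting the large values of $\nabla F$ produces something that is no longer a gradient. The next theorem, which is the heart of the paper, bounds the cost of repairing this.

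\begin{theorem}\label{thm:trunc}
Let $1<p<\infty$, $p\neq2$, and $\gamma(p)<\gamma<1/3$. Let $n$ be sufficiently large in terms of $p$ and $\gamma$, and put $\Gamma=\lambda^\gamma$. Suppose that $T>0$ and that $F$ is an ensemble on an $n$-point metric space with
\[
 \|\nabla F\|_p\leq\lambda^2,
 \qquad
 \m(|\nabla F|>u)\leq2u^{-p}\quad(T\leq u\leq e^\Gamma T).
\]
Then there is an ensemble $f$ such that
\[
 \big\|\nabla f-\nabla F\,\one_{|\nabla F|\leq T}\big\|_p^p\leq\Gamma,
 \qquad
 \|\nabla f\|_\infty\leq e^\Gamma T,
 \qquad
 \|\nabla f\|_1\leq e^\Gamma\big(\|\nabla F\|_1+T^{1-p}\big).
\]
\end{theorem}

\subsection{Proof overview}

To embed $X$ by sampling, it suffices to find an ensemble whose gradient has nearly the same $L_p$ norm on every edge, and whose $L_1$ and $L_\infty$ norms are at most $K^{O(1)}$. As in \cite{OAI}, we multiply the coordinates of $X$ by a power-law variable. On every edge, the values of the gradient between $1$ and $K$ then carry $p$-th power mass $p\log K$. Theorem~\ref{thm:trunc} isolates these values with an error of mass $O(\Gamma)$, so $\log K\asymp\varepsilon^{-p}\Gamma$ is enough.

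To truncate at a height $t$, one would like to project the truncated gradient back onto the space of gradients. We construct a projection that recovers a function on a prescribed set $Z$ of terminals and loses $(\log|Z|)^{a+o(1)}$ in $L_p$. The loss does not depend on the size of the rest of the graph.

To exploit this, we split $F$ into $B$ layers. At a point $x$, the $b$-th layer lives between the two radii at which the ball around $x$ has $n^{1-(b-1)/B}$ and $n^{1-b/B}$ points. Locally, a layer is described by $n^{1/B}$ terminals, so the loss drops to about $\Lambda=(\lambda/B)^a$.

Two devices keep the $B$ errors from adding up. First, the layers are defined by a first-passage rule. They therefore share the mass of $\nabla F$, and each is projected using edge lengths that reflect its own share. Second, they are reassembled through nested clipping maps. The chain rule then makes the total error a convex combination of the individual errors.

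The price is that, for a given edge and a given point of $\Omega$, each layer can spoil one choice of $t$. We therefore average over $10B$ well-separated heights. Up to factors of $\log\lambda$, these heights carry mass $B$, and the averaged error has mass $B(\Lambda/B)^p$. The two agree when $B=\Lambda$, that is, when $B=\lambda^{a/(1+a)}$.

\subsection{Notation}

We write $\log$ for the natural logarithm, $p'=p/(p-1)$, and $[u]_c=\max\{-c,\min\{u,c\}\}$. In view of the Johnson--Lindenstrauss lemma we assume $p\neq2$, and we may also assume $\gamma<1/3$. Fix $\alpha\in(a,1/2)$ with $\alpha/(1+\alpha)<\gamma$, and put
\[
 B=\lceil\lambda^{\alpha/(1+\alpha)}\rceil,
 \qquad
 \Lambda=(\lambda/B)^\alpha,
 \qquad
 R=\lambda^{C_1}.
\]
Here $C_1=C_1(p)$ is a large constant chosen in Section~\ref{sec:height}. For large $n$ we have $1\leq\Lambda\leq B\leq\lambda$. The letter $C$ and all implied constants depend only on $p,\gamma,\alpha$ and may change from line to line. Exponents written as $\pl$ do not depend on $C_1$.

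\subsection*{Attribution and AI disclosure}

The outer framework comes from \cite{OAI}: the power-law measure, projection onto gradients with weights chosen by a fixed-point argument, averaging over truncation heights, and Poisson sampling. The entropy computation in Section~\ref{sec:proj} adapts the one of Gurel-Gurevich, Nachmias and Sachdeva \cite{GGNS}. The weak type bound in that section uses the obstacle method of Ouyang, Spector and Stockdale \cite{OSS}, which was extended to manifolds in \cite{CJLL} and to graphs by Wang \cite{Wang}. Indexing scales by volume is the idea behind measured descent \cite{KLMN}, and Lemma~\ref{lem:kernel} is in the spirit of the partitions of unity of Lee and Naor \cite{LeeNaor}. The projection with terminals and the layered truncation are the contributions of this paper. The argument and the text were produced by an AI system.

\section{Dimension reduction by truncation}\label{sec:reduction}

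Here we derive Theorem~\ref{thm:main} from Theorem~\ref{thm:trunc}. We need the following projection, which is constructed in Section~\ref{sec:proj}.

\begin{proposition}\label{prop:proj}
Let $(V,E)$ be a finite connected loopless multigraph with oriented edges of lengths $w_e>0$. For $e=(x,y)$, put $Du(e)=(u(x)-u(y))/w_e$. Let $\emptyset\neq Z\subseteq V$ and $L\geq\max\{1,\log|Z|\}$, and let $v(e)\in L_p(\m)$ satisfy $\|v(e)\|_p\leq1$ for all $e\in E$. Then there is a linear map $P:\R^E\to\R^V$ such that
\begin{enumerate}
\item[(i)] $PDu-u$ is constant on $Z$ for every $u\in\R^V$;
\item[(ii)] every row of the matrix $DP$ has $\ell_1$ norm at most $CL$;
\item[(iii)] $\|(DPv)(e)\|_p\leq CL^\alpha$ for every $e\in E$.
\end{enumerate}
\end{proposition}

Let $P_0$ be the map obtained for the complete graph on $X$ with $w=d$, $Z=X$ and $v=0$. Then $\nabla P_0$ fixes gradients, and for every family $(v(e))_e$ of functions,
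\begin{equation}\label{eq:crude}
 \max_e\|(\nabla P_0v)(e)\|_r\leq C\lambda\max_e\|v(e)\|_r
 \qquad(1\leq r\leq\infty).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:main} given Theorem~\ref{thm:trunc}]
By \cite{Ball} we may assume that $X\subseteq\ell_p^{n^2}$. Let $\log K=C_2\varepsilon^{-p}\Gamma$, with $C_2$ a large constant. If $n$ is bounded or $\log K\geq\lambda$, then $n^2$ coordinates already meet the required bound. So assume that $n$ is large and $\log K<\lambda$, and put $M=Ke^{2\Gamma}$.

\smallskip
\paragraph{\bf A power-law ensemble.}
On $\{1,\dots,n^2\}\times(0,\infty)$, let $\m$ be the product of counting measure and $ps^{-p-1}\,ds$. Let $\psi$ be the gradient of the function $x\mapsto sx_i$ attached to the point $(i,s)$. Direct integration gives $\m(|\psi|>u)=u^{-p}$ for all $u>0$. Set
\[
 F=P_0\big(\psi\,\one_{1/M<|\psi|\leq M}\big),\qquad g=\nabla F.
\]
Then $F$ is bounded and vanishes outside a set $\Omega$ of finite measure. By \eqref{eq:crude}, $\|g\|_p\leq C\lambda(\log M)^{1/p}\leq\lambda^2$ and $\|g\|_1\leq C\lambda M^{p-1}$. Since $\nabla P_0\psi=\psi$, we also have
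\[
 g=\psi+\psi'+\psi'',\qquad|\psi'|\leq C\lambda/M,\qquad\|\psi''\|_1\leq C\lambda M^{1-p}.
\]
For $1\leq u\leq Ke^\Gamma$ this gives $|\psi'|\leq u/\lambda$ and $\m(|\psi''|>u/\lambda)\leq u^{-p}/\lambda$. Hence
\[
 \m(|g|>u)=(1+O(1/\lambda))u^{-p}\qquad(1\leq u\leq Ke^\Gamma),
\]
and so $\|g\one_{1<|g|\leq K}\|_p^p=p\log K+O(1)$.

Apply Theorem~\ref{thm:trunc} with $T=K$ and with $T=1$. The difference of the two ensembles has gradient within $2\Gamma^{1/p}$ of $g\one_{1<|g|\leq K}$ in $L_p$. Divide it by $(p\log K)^{1/p}$. If $C_2$ is large, the resulting ensemble $f$ satisfies
\[
 \big|\|\nabla f\|_p-1\big|\leq\varepsilon/20,
 \qquad
 \|\nabla f\|_1,\ \|\nabla f\|_\infty\leq N:=K^{O(1)}.
\]

\smallskip
\paragraph{\bf Sampling.}
Let $0<\eta\leq1$, and let $\xi:X\to\R$ be the sum of $f$ over a Poisson process on $\Omega$ with intensity $\eta\m$. Fix an edge $e$, and write $v=\nabla f(e)$ and $\Sigma=\nabla\xi(e)$. Then
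\[
 \E|\Sigma|\leq\eta N,
 \qquad
 \E e^{|\Sigma|/N}\leq\exp\int(e^{|v|/N}-1)\,d\m\leq e^2.
\]
Thus $(\E|\Sigma|^r)^{1/r}\leq CrN$ for $r\geq1$. With $\phi(u)=|u|^{p-1}\operatorname{sgn}u$, Mecke's formula \cite[Theorem~4.1]{LP} gives
\[
 \E|\Sigma|^p=\E[\Sigma\,\phi(\Sigma)]=\eta\int v\,\E\phi(v+\Sigma)\,d\m.
\]
We have $|\phi(v+\Sigma)-\phi(v)|\leq C(|\Sigma|^{p-1}+N^{p-2}|\Sigma|)$. The expectation of the right side is at most $C\eta^{\min\{p-1,1/2\}}N^{p-1}$, by Jensen's inequality if $p<2$ and by Cauchy--Schwarz if $p>2$. So for a suitable $\eta=(\varepsilon/N)^{O(1)}$,
\[
 \big|\eta^{-1}\E|\Sigma|^p-\|v\|_p^p\big|\leq\varepsilon/100.
\]

Take $k$ independent copies $\xi_1,\dots,\xi_k$ of $\xi$, and let $q=3\lambda$. By symmetrization and Khintchine's inequality, the $q$-th moment norm of $k^{-1}\sum_j|\nabla\xi_j(e)|^p-\E|\Sigma|^p$ is at most $C\sqrt{q/k}\,(qN)^p$. For some $k=K^{O(1)}$ this is at most $\varepsilon\eta/100$. By Markov's inequality, the deviation then exceeds $3\varepsilon\eta/100$ with probability at most $n^{-3}$. Hence there is an outcome for which the map $(\eta k)^{-1/p}(\xi_1,\dots,\xi_k)$ preserves all distances up to a factor $1\pm\varepsilon/5$. Its distortion is at most $1+\varepsilon$.
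\end{proof}

\section{Proof of the truncation theorem}\label{sec:iteration}

The next proposition truncates at a single height $t$. It removes most of a large gradient unless one of $B$ numbers, which do not depend on $t$, lies near $t$. We prove it in Section~\ref{sec:height}.

\begin{proposition}\label{prop:height}
Let $n$ be large, and let $F$ be an ensemble such that $g=\nabla F$ satisfies $\|g\|_p\leq2\lambda^2$. For every edge there are measurable functions $s_1,\dots,s_B$ on $\Omega$ with the following property. If $t>0$, $1\leq A\leq\lambda$ and $\|g\one_{t<|g|\leq tR^2}\|_p\leq A$, then there is an ensemble $S$ with
\[
 \nabla S=(1-\mu)g+W+\zeta,
\]
where
\begin{enumerate}
\item[(a)] $0\leq\mu\leq1$, and $\mu=0$ wherever $|g|\leq t$;
\item[(b)] $\mu\geq4/5$ wherever $|g|\geq tR^3$ and no $s_b$ lies in $[t/R,tR^3)$;
\item[(c)] $\|W\|_p\leq C\Lambda A$, and at each point either $W=0$ or $t<|W|\leq tR^3$;
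\item[(d)] $\|\zeta\|_p\leq\lambda^{-2}$.
\end{enumerate}
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:trunc} given Proposition~\ref{prop:height}]
Put
\[
 h=10B,\qquad J=\lceil4\log_2\lambda\rceil,\qquad T_j=TR^{4hj},\qquad\Xi=(B\log R)^{1/p}.
\]
For large $n$, both $\log(T_J/T)$ and $(J\Xi)^p$ are $o(\Gamma)$. We construct ensembles $F_0=F,F_1,\dots,F_J$. Write $g=\nabla F$ and $g_j=\nabla F_j$.

To obtain $F_j$, apply Proposition~\ref{prop:height} to $F_{j-1}$ at the heights $t=T_{j-1}R^{4i-3}$, $1\leq i\leq h$, with $A=(C\log R)^{1/p}$. Then average the $h$ resulting ensembles. The hypotheses are checked below. We get
\[
 g_j=(1-\mu_j)g_{j-1}+W_j+\zeta_j,\qquad0\leq\mu_j\leq1,\qquad\|\zeta_j\|_p\leq\lambda^{-2},
\]
and $\mu_j=0$ wherever $|g_{j-1}|\leq RT_{j-1}$. The $h$ intervals $[t/R,tR^3)$ are disjoint, so at most $B$ of them contain some $s_b$. Therefore $\mu_j\geq1/2$ wherever $|g_{j-1}|\geq T_j$.

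By (c), the nonzero errors at different heights have geometrically separated sizes. Their sum is thus at most twice the largest of them. Since $\Lambda\leq h$, we obtain
\[
 |W_j|\leq T_j,\qquad
 \|W_j\|_p\leq Ch^{1/p-1}\Lambda A\leq C\Xi,\qquad
 \|W_j\|_1\leq\pl T^{1-p}.
\]
Let $\overline W_j=\sum_{i\leq j}|W_i|$ and $\overline\zeta_j=\sum_{i\leq j}|\zeta_i|$. By induction,
\begin{equation}\label{eq:invariants}
 |g_j|\leq|g|+\overline W_j+\overline\zeta_j,
 \qquad
 |g_j|\leq2^{-j}|g|+2T_j+\overline\zeta_j.
\end{equation}
For the second bound, consider separately the cases $|g_{j-1}|<T_j$ and $|g_{j-1}|\geq T_j$.

The first bound gives $\|g_j\|_p\leq2\lambda^2$. For $j<J$ and $RT_j\leq u\leq T_{j+1}$, the second gives
\[
 \m(|g_j|>u)\leq\m(|g|>u/4)+\m(\overline\zeta_j>u/4)\leq Cu^{-p}.
\]
So $\|g_j\one_{t<|g_j|\leq tR^2}\|_p^p\leq C\log R$ at every height used in the next round, and the construction can continue.

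We claim that
\begin{equation}\label{eq:close}
 \|g_J-g\one_{|g|\leq T}\|_p\leq CJ\Xi.
\end{equation}
On $\{|g|\leq T\}$, if $\mu_j\neq0$ then $|g_{j-1}|>2T$, so $|g_{j-1}-g|\geq|g|$. By convexity, $|(1-\mu_j)g_{j-1}-g|\leq|g_{j-1}-g|$. Hence $|g_J-g|\leq\overline W_J+\overline\zeta_J$ on this set. On $\{T<|g|\leq T_J\}$, use the first bound in \eqref{eq:invariants} and $\|g\one_{T<|g|\leq T_J}\|_p^p\leq C\log(T_J/T)$. On $\{|g|>T_J\}$, which has measure at most $2T_J^{-p}$, use the second bound. This proves \eqref{eq:close}.

Finally, let $v=[g_J]_c$ with $c=\min\{2T_J,|g|+\overline W_J\}$. By \eqref{eq:invariants},
\[
 \|g_J-v\|_p\leq2^{-J}\lambda^2+J\lambda^{-2}\leq1/\lambda.
\]
Put $f=P_0v$. Since $g_J$ is a gradient, \eqref{eq:crude} gives $\|\nabla f-g_J\|_p\leq C$, as well as
\[
 \|\nabla f\|_\infty\leq C\lambda T_J,
 \qquad
 \|\nabla f\|_1\leq C\lambda\max_e\|g(e)\|_1+\pl T^{1-p}.
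\]
Together with \eqref{eq:close}, these are the required estimates; in the theorem, $\|\nabla F\|_1$ on the right side denotes the maximum over edges.
\end{proof}

\section{Truncation at one height}\label{sec:height}

This section proves Proposition~\ref{prop:height}. Put $t_1=tR$ and $t_2=tR^2$. Call a function on $\Omega$ \emph{small} if its $L_p$ norm is at most $\pl R^{-1/p'}$. We choose $C_1$ so large that every small function arising below has norm at most $\lambda^{-2}$, and every factor $\pl$ below is less than $R^{1/p'}/3$. Since $\|\xi\|_p^p\leq\|\xi\|_\infty^{p-1}\|\xi\|_1$,
\begin{equation}\label{eq:small}
 \xi\text{ is small if }|\xi|\leq\pl u\text{ and }\|\xi\|_1\leq\pl(uR)^{1-p}\text{ for some }u>0.
\end{equation}

We also use a chain rule for clipping. For $u,u'\in\R$ and $c,c'>0$,
\begin{equation}\label{eq:chain}
 [u]_c-[u']_{c'}=m(u-u')+(1-m)\xi,\qquad0\leq m\leq1,\qquad|\xi|\leq|c-c'|,
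\end{equation}
where $m=1$ if $|u|\leq c$ and $|u'|\leq c'$. To see this, differentiate along the segment from $(u',c')$ to $(u,c)$. Then $m$ is the fraction of the segment that lies in the convex set $\{|u|\leq c\}$.

\begin{lemma}\label{lem:kernel}
Let $\rho:X\to(0,\infty)$ be $1$-Lipschitz. There are probability vectors $\kappa_x$ on $X$, supported on $\{z:d(x,z)<\rho(x)\}$, such that for all $x,y\in X$,
\[
 \sum_z|\kappa_x(z)-\kappa_y(z)|\leq C\lambda\,d(x,y)/\rho(x).
\]
\end{lemma}

\begin{proof}
Let $r_x(z)=\min\{1,d(x,z)/\rho(x)\}$, and let $\kappa_x$ be proportional to $\varphi_x(z)=n^{1-r_x(z)}-1$. We may assume that $d(x,y)\leq\rho(x)/\lambda$. Since $|r_x(z)-r_y(z)|\leq2d(x,y)/\rho(x)$,
\[
 |\varphi_x(z)-\varphi_y(z)|\leq C\lambda\frac{d(x,y)}{\rho(x)}(1+\varphi_x(z)).
\]
Sum over $z$ and use $\sum_z\varphi_x(z)\geq\varphi_x(x)=n-1$.
\end{proof}

\subsection{The layers}

Let $\delta$ be the smallest positive distance in $X$. For $1\leq b\leq B$, let $\rho_b(x)$ be the least $r\geq\delta$ for which the closed ball of radius $r$ about $x$ has at least $n^{1-b/B}$ points. Let $\rho_0$ be a constant with $\rho_0\geq\rho_1$ and $|F|\leq t\rho_0$. The functions $\rho_0\geq\dots\geq\rho_B=\delta$ are $1$-Lipschitz. A ball about $x$ of radius less than $\rho_{b-1}(x)$ has at most $n^{1-(b-1)/B}$ points.

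Let $\kappa^b$ be the kernel given by Lemma~\ref{lem:kernel} for $\rho_b$, and define
\[
 q_b(x,u)=\sum_z\kappa^b_x(z)\left(1-\frac{|u-F(z)|}{t\rho_b(x)}\right)_+,
 \qquad
 Q_b=q_1\cdots q_b,
 \qquad
 \Phi_b(x)=\int_{-\infty}^{F(x)}Q_b(x,u)\,du.
\]
Set $Q_0=1$ and $\Phi_0=F$. Since $\int q_b(x,u)\,du=t\rho_b(x)$, we have $|\Phi_b|\leq t\rho_b$ for all $b$. The \emph{layers} are
\[
 G_b=\Phi_{b-1}-\Phi_b,\qquad|G_b|\leq2t\rho_{b-1}.
\]

Fix an edge $e=(x,y)$. Lemma~\ref{lem:kernel} gives
\[
 \sup_u|q_j(x,u)-q_j(y,u)|\leq C\lambda\frac{d(x,y)}{\rho_j(x)},
 \qquad
 \int|q_b(x,u)-q_b(y,u)|\,du\leq C\lambda t\,d(x,y).
\]
Moreover,
\[
 |Q_b(x,u)-Q_b(y,u)|\leq|q_b(x,u)-q_b(y,u)|+q_b(x,u)\sum_{j<b}|q_j(x,u)-q_j(y,u)|.
\]
As $\rho_b\leq\rho_j$, the integral of the left side is at most $C\lambda^2t\,d(x,y)$.

Let $\overline Q_b$ be the mean of $Q_b(x,\cdot)$ on the interval between $F(x)$ and $F(y)$, or its value at $F(x)$ if these coincide. Then $\nabla\Phi_b=\overline Q_bg+O(\lambda^2t)$. With $\mu_b=\overline Q_{b-1}-\overline Q_b\geq0$, we obtain
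\begin{equation}\label{eq:layers}
 \nabla G_b=\mu_bg+O(\lambda^2t),
 \qquad
 \sum_{b=1}^B\mu_b+\overline Q_B=1,
 \qquad
 |\nabla\Phi_B|\leq2t.
\end{equation}

The functions $s_b$ of the proposition are
\[
 s_b=o_b(x)+\frac{|F(x)-F(y)|}{\rho_b(x)},
 \qquad\text{where}\qquad
 o_b(x)=\sum_z\kappa^b_x(z)\frac{|F(x)-F(z)|}{\rho_b(x)}.
\]
They do not depend on $t$, and $\|o_b(x)\|_p\leq2\lambda^2$. Since $\mu_b$ is at most the mean of $1-q_b(x,\cdot)$, and $\int Q_B\,du\leq t\delta$,
\begin{equation}\label{eq:mub}
 \mu_b\leq s_b/t,\qquad\overline Q_B\leq t/|g|.
\end{equation}

Finally, write $\nabla G_b=v^0+v^1+v^2$, where $v^1=\mu_bg\one_{t<|g|\leq t_2}$ and $v^2=\mu_bg\one_{|g|>t_2}$. Then
\[
 |v^0|\leq C\lambda^2t,\qquad\|v^2\|_1\leq\pl t_2^{1-p}.
\]
The \emph{share} of the $b$-th layer on the edge $e$ is $\ell_b(e)=\lambda^{-1}+\|v^1(e)\|_p$. Because $\sum_b\mu_b^p\leq1$,
\begin{equation}\label{eq:shares}
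 \lambda^{-1}\leq\ell_b\leq2\lambda,\qquad\sum_b\ell_b^p\leq CA^p.
\end{equation}

\subsection{Splitting a layer}

Fix $b$. List the points of $X$ in nondecreasing order of $\rho_b$, and keep $x$ if $d(x,z)>\rho_b(x)+\rho_b(z)$ for every $z$ kept earlier. The set $Z_b$ of kept points satisfies $d(x,Z_b)\leq2\rho_b(x)$ for all $x$. The closed balls of radius $\rho_b(z)$ about its points $z$ are disjoint.

\begin{lemma}\label{lem:split}
There are ensembles $H^0,H^1,H^2$ whose sum equals $G_b$ on $Z_b$, such that
\begin{gather*}
 |\nabla H^0|\leq\pl t,\qquad
 \|\nabla H^1\|_p\leq C\Lambda\ell_b,\qquad
 |\nabla H^1|\leq\pl t_2,\\
 \|\nabla H^2\|_1\leq\pl t_2^{1-p},\qquad
 \|H^2(x)\|_1\leq\pl t_2^{1-p}\rho_{b-1}(x).
\end{gather*}
\end{lemma}

\begin{proof}
Write $\rho=\rho_{b-1}$. Let $\chi_z(x)=\kappa_x(z)$, where $\kappa$ is the kernel for $\rho/10$, so that $\sum_z\chi_z=1$. The support $U_z$ of $\chi_z$ lies within distance $\rho(z)/9$ of $z$. If $U_z$ contains at least two points of $Z_b$, then $\rho_b<2\rho(z)/9$ at each of them. Their disjoint balls then lie within distance $\rho(z)/3$ of $z$. In all cases,
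\[
 |Z_b\cap U_z|\leq n^{1/B}.
\]

Adjoin a vertex $*$ and, for each $x\in X$, an edge $(x,*)$ with $d(x,*)=\rho(x)$ and $\ell_b=1$. Put $G_b(*)=\chi_z(*)=\rho(*)=0$. On the new edges, let $v^1=v^2=0$ and $v^0=\nabla G_b$, so that $|v^0|\leq2t$. For any edge $e=(x,y)$, define
\[
 k_z(e)=\chi_z(x)+\lambda^{-1}\rho(y)|\nabla\chi_z(e)|.
\]
This is positive if $e$ meets $U_z$, and $\sum_zk_z(e)\leq C$ by Lemma~\ref{lem:kernel}.

For each $z$, form a multigraph by keeping the edges that meet $U_z$ and identifying $X\setminus U_z$ with $*$. Give $e=(x,y)$ the length $w_e=d(x,y)\ell_b(e)k_z(e)$. Since
\[
 \nabla(\chi_zG_b)=\chi_z(x)\nabla G_b+G_b(y)\nabla\chi_z,
\]
we can write $D(\chi_zG_b)=v_z^0+v_z^1+v_z^2$, with $v_z^j=\chi_z(x)v^j/(\ell_bk_z)$ for $j=1,2$. These satisfy
\[
 |v_z^0|\leq\pl t,\qquad\|v_z^1\|_p\leq1,\qquad|v_z^1|\leq\lambda t_2,\qquad\|v_z^2\|_1\leq\pl t_2^{1-p}.
\]

Apply Proposition~\ref{prop:proj} to $v_z^1$, with terminals $(Z_b\cap U_z)\cup\{*\}$ and $L=1+\lambda/B$. Call the resulting map $P_z$. Let $H_z^j=P_zv_z^j-(P_zv_z^j)(*)$, extended by zero outside $U_z$, and let $H^j=\sum_zH_z^j$.

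By (i), $\sum_jH_z^j=\chi_zG_b$ on $Z_b$. Also $\nabla H_z^j=\ell_bk_z\,DP_zv_z^j$ on the edges meeting $U_z$, and $\nabla H_z^j=0$ on the others. Sum over $z$. Part (iii) gives the $L_p$ bound, and part (ii) gives the other gradient bounds. The last estimate is the bound on $\nabla H^2$ for the edge $(x,*)$.
\end{proof}

\subsection{Reassembling the layers}

We define ensembles $S_B,S_{B-1},\dots,S_0$ with $|S_b|\leq2t\rho_b$, starting from $S_B=\Phi_B$. Suppose that $S_b$ has been defined. Write $\rho=\rho_b$ and $\kappa=\kappa^b$, and take $H^0,H^1,H^2$ from Lemma~\ref{lem:split}. Put
\[
 \sigma(x)=\rho(x)/\lambda+\operatorname{dist}(x,Z_b),
\]
where the distance is measured along paths in which an edge $e=(x,y)$ has length $\ell_b(e)d(x,y)$. Then $\rho/\lambda\leq\sigma\leq5\lambda\rho$ and $|\nabla\sigma|\leq2\ell_b$. Define
\[
 c=t_1\sigma,\qquad\theta=\min\{1,(2-o_b/t_2)_+\},\qquad U=G_b+S_b-H^0-H^1,
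\]
and
\[
 Y(x)=\theta(x)\sum_z\kappa_x(z)\big[U(x)-H^2(z)\big]_{c(x)},
 \qquad
 S'=H^0+H^1+Y,
 \qquad
 S_{b-1}=[S']_{2t\rho_{b-1}}.
\]
If $\theta=1$, $H^2=0$ and no clip were active, we would simply have $S_{b-1}=G_b+S_b$. Note that
\begin{equation}\label{eq:theta}
 \m(\theta(x)<1)\leq(2\lambda^2/t_2)^p.
\end{equation}

\begin{lemma}\label{lem:rare}
If $d(x,z)\leq3\rho(x)$, then $u=U(x)-H^2(z)$ satisfies
\[
 \m(|u|>c(x))\leq(C\Lambda/t_1)^p,
 \qquad
 \|(|u|-c(x))_+\|_1\leq\pl t_1^{1-p}\rho(x).
\]
\end{lemma}

\begin{proof}
We have
\[
 u=S_b(x)+(G_b-H^0-H^1-H^2)(x)+(H^2(x)-H^2(z)).
\]
The middle function vanishes on $Z_b$ and has gradient $\sum_j(v^j-\nabla H^j)$. Sum this gradient along a shortest path from $x$ to $Z_b$. We obtain $u=u^0+u^1+u^2$ with
\[
 |u^0|\leq\pl t\sigma(x)\leq c(x)/3,\qquad
 \|u^1\|_p\leq C\Lambda\sigma(x),\qquad
 \|u^2\|_1\leq\pl t_2^{1-p}\sigma(x).
\]
Both claims follow from Markov's inequality.
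\end{proof}

\begin{lemma}\label{lem:edge}
On every edge,
\[
 \nabla Y=m\nabla U+(1-m)\xi+(\text{a small function}),
\]
where $0\leq m\leq1$, $|\xi|\leq2t_1\ell_b$ and $\|1-m\|_1\leq(C\Lambda/t_1)^p$. Moreover, $m=0$ wherever $|g|\geq2t_2$ and $s_b\geq3t_2$.
\end{lemma}

\begin{proof}
Let $e=(x,y)$ and $d=d(x,y)$. The set
\[
 \mathcal B=\{|F(x)-F(y)|\geq t_2\max\{\rho(x),d\}\}
\]
has measure at most $(2\lambda^2/t_2)^p$. On it, $|\nabla Y|\leq(c(x)+c(y))/d\leq15\lambda|g|/R$, which is small. So we put $m=\xi=0$ on $\mathcal B$ and work on its complement. By \eqref{eq:small} with $u=t_1$, whenever $d(x',z)\leq3\rho(x')$,
\begin{equation}\label{eq:H2}
 \rho(x')^{-1}\min\{2c(x'),|H^2(x')-H^2(z)|\}\quad\text{is small}.
\end{equation}

\smallskip
\emph{Case 1: $d\leq\rho(x)/2$.}
Every $z$ in the support of $\kappa_x$ or $\kappa_y$ satisfies $d(x,z)\leq3\rho(x)$ and $d(y,z)\leq3\rho(y)$. Write $Y_z(x')=[U(x')-H^2(z)]_{c(x')}$. Then
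\begin{align*}
 Y(x)-Y(y)={}&\theta(x)\sum_z\kappa_x(z)\big(Y_z(x)-Y_z(y)\big)\\
 &+\theta(x)\sum_z\big(\kappa_x(z)-\kappa_y(z)\big)\big(Y_z(y)-Y_y(y)\big)
 +\big(\theta(x)-\theta(y)\big)\sum_z\kappa_y(z)Y_z(y).
\end{align*}
After division by $d$, the second term is small by Lemma~\ref{lem:kernel} and \eqref{eq:H2}. Lemma~\ref{lem:kernel} and $\|g\|_p\leq2\lambda^2$ give $\|o_b(x)-o_b(y)\|_p\leq\pl d/\rho(x)$. So the third term, divided by $d$, has norm at most $\pl t_1/t_2$ and is small too.

Apply \eqref{eq:chain} to each difference in the first term, obtaining coefficients $m_z$, and put $m=\theta(x)\sum_z\kappa_x(z)m_z$. The first term, divided by $d$, differs from $m\nabla U$ by at most $(\theta(x)-m)|\nabla c|\leq(1-m)2t_1\ell_b$. The bound on $\|1-m\|_1$ follows from \eqref{eq:theta} and Lemma~\ref{lem:rare}. If $s_b\geq3t_2$, then either $\theta(x)=0$ or we are in $\mathcal B$, so $m=0$.

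\smallskip
\emph{Case 2: $d>\rho(x)/2$.}
Now $\rho(x),\rho(y)\leq3d$, and $\mathcal B$ contains $\{|g|\geq2t_2\}$. Let $Y^\circ=[U-H^2]_c$. By \eqref{eq:theta} and \eqref{eq:H2}, $(Y-Y^\circ)/\rho$ is small at $x$ and at $y$. Hence $\nabla Y-\nabla Y^\circ$ is small. By \eqref{eq:chain},
\[
 \nabla Y^\circ=m(\nabla U-\nabla H^2)+(1-m)\xi,
\]
and Lemma~\ref{lem:rare} bounds $\|1-m\|_1$. Where $|\nabla H^2|\leq t_1$, the term $m\nabla H^2$ is small by \eqref{eq:small}. The set $\{|\nabla H^2|>t_1\}$ has measure at most $\pl t_2^{1-p}/t_1\leq t_1^{-p}$. Since $|\nabla Y|\leq\pl t_1$, the restriction of $\nabla Y$ to this set is small by \eqref{eq:small}. We redefine $m=\xi=0$ there.
\end{proof}

The outer clip in the definition of $S_{b-1}$ is also rarely active. Indeed, $S'-\Phi_{b-1}=(Y-U)+(S_b-\Phi_b)$, and
\[
 |Y-U|(x)\leq c(x)(1-\theta(x))+\sum_z\kappa_x(z)\Big(\big(|U(x)-H^2(z)|-c(x)\big)_++|H^2(z)|\Big).
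\]
By \eqref{eq:theta} and Lemmas~\ref{lem:split} and~\ref{lem:rare}, the right side has $L_1$ norm at most $\pl t_1^{1-p}\rho_{b-1}(x)$. Since $|\Phi_{b-1}|\leq t\rho_{b-1}$, the outer clip does not increase the distance to $\Phi_{b-1}$. Adding the contributions of at most $B$ steps, we get
\[
 \|S'(x)-\Phi_{b-1}(x)\|_1\leq\pl t_1^{1-p}\rho_{b-1}(x).
\]
Thus $|S'(x)|>2t\rho_{b-1}(x)$ only on a set of measure at most $\pl t_1^{1-p}/t$. By \eqref{eq:chain},
\begin{equation}\label{eq:outer}
 \nabla S_{b-1}=m'\nabla S'+(1-m')\xi',\qquad|\xi'|\leq2t,\qquad\|1-m'\|_1\leq\pl t_1^{1-p}/t,
\end{equation}
with $0\leq m'\leq1$.

\begin{proof}[Proof of Proposition~\ref{prop:height}]
Take $S=S_0$, and restore the index $b$. Lemma~\ref{lem:edge} and \eqref{eq:outer} give, up to a small function,
\[
 \nabla S_{b-1}=m_b'm_b(\nabla G_b+\nabla S_b)+m_b'(1-m_b)(\nabla H_b^0+\nabla H_b^1+\xi_b)+(1-m_b')\xi_b'.
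\]
Put
\[
 M_b=\prod_{j\leq b}m_j'm_j,\qquad\omega_b=M_{b-1}m_b'(1-m_b),\qquad\omega_b'=M_{b-1}(1-m_b'),
\]
so that $\sum_b(\omega_b+\omega_b')=1-M_B\leq1$. Unrolling the recursion gives, up to a small function,
\[
 \nabla S=\sum_bM_b\nabla G_b+M_B\nabla\Phi_B+\sum_b\omega_b(\nabla H_b^0+\nabla H_b^1+\xi_b)+\sum_b\omega_b'\xi_b'.
\]
Now use $g=\sum_b\nabla G_b+\nabla\Phi_B$ and \eqref{eq:layers}. We find that
\[
 \nabla S=(1-\mu)g+W+O\big(\pl t(1-M_B)\big)+(\text{a small function}),
\]
where
\[
 \mu=\sum_b(1-M_b)\mu_b\in[0,1-M_B],
 \qquad
 W=\sum_b\omega_b(\nabla H_b^1+\xi_b).
\]
We have $\|t(1-M_B)\|_1\leq\pl t_1^{1-p}$, so $t(1-M_B)$ is small by \eqref{eq:small} with $u=t$. The same is then true of $\mu g\one_{|g|\leq t}$, and we may redefine $\mu$ to be zero where $|g|\leq t$. This gives (a).

For (b), suppose that $|g|\geq tR^3$ and that no $s_b$ lies in $[t/R,tR^3)$. If $s_b\geq tR^3$, then $M_b=0$ by Lemma~\ref{lem:edge}. Otherwise $\mu_b\leq1/R$ by \eqref{eq:mub}. Hence
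\[
 1-\mu=\overline Q_B+\sum_bM_b\mu_b\leq R^{-3}+B/R\leq1/5.
\]

For (c), recall that $\sum_b\omega_b\leq1$ and $\|\omega_b\|_1\leq(C\Lambda/t_1)^p$. By Jensen's inequality, Lemma~\ref{lem:split} and \eqref{eq:shares},
\[
 \|W\|_p^p\leq C\sum_b\Big(\|\nabla H_b^1\|_p^p+(t_1\ell_b)^p\|\omega_b\|_1\Big)
 \leq C\Lambda^p\sum_b\ell_b^p\leq C\Lambda^pA^p.
\]
Also $|W|\leq\pl t_2\leq tR^3$. Since $\|\omega_b\|_{p'}\leq(C\Lambda/t_1)^{p-1}$, H\"older's inequality gives $\|W\|_1\leq\pl t_1^{1-p}$. So $W\one_{|W|\leq t}$ is small by \eqref{eq:small}, and we move it into $\zeta$. All the terms collected in $\zeta$ are small, which gives (d).
\end{proof}

\section{Construction of the projection}\label{sec:proj}

It remains to prove Proposition~\ref{prop:proj}. We use three classical facts \cite[Chapters~III--IV]{Stein}; see also \cite{Cowling}. If $e^{-s\Delta}$ is a symmetric Markov semigroup and $1<r<\infty$, then
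\begin{equation}\label{eq:stein}
 \Big\|\sup_{s>0}|e^{-s\Delta}f|\Big\|_r
 +\Big\|\Big(\int_0^\infty s|\Delta e^{-s\Delta}f|^2\,ds\Big)^{1/2}\Big\|_r\leq C_r\|f\|_r,
 \qquad
 \|\Delta^{iu}\|_{r\to r}\leq C_re^{C|u|}
\end{equation}
for $u\in\R$, with constants independent of the semigroup. Powers of $\Delta$ are defined to vanish on constants. Below, norms refer to the measure indicated on $V$, $Z$ or $E$, except where $L_p(\m)$ is written explicitly.

\begin{proof}[Proof of Proposition~\ref{prop:proj}]
If $|Z|=1$, take $P=0$. Otherwise, fix for now a strictly positive probability vector $\nu$ on $E$, and let $\cE(u,u')=\sum_e\nu_eDu(e)Du'(e)$. Let $\cH:\R^Z\to\R^V$ be harmonic extension for $\cE$. It is a Markov kernel from $V$ to $Z$. Let $\res$ denote restriction to $Z$. Define measures
\[
 \pi_0(x)=\sum_{e\ni x}\nu_e,\qquad\pi=\pi_0+\pi_0\cH\ \text{ on }V,\qquad\bar\pi=\pi\cH=2\pi_0\cH\ \text{ on }Z.
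\]
Both $\pi$ and $\bar\pi$ have mass $4$, and $\bar\pi\leq2\pi$ on $Z$. By Jensen's inequality, $\cH:L_r(\bar\pi)\to L_r(\pi)$ is a contraction for all $r\geq1$.

Let $\Delta$ be the operator of the form $\cE$ on $L_2(\pi)$. Let $\bar\Delta$ be the operator of the form $\cE(\cH\cdot,\cH\cdot)$ on $L_2(\bar\pi)$. Both are Laplacians of connected weighted graphs, the second being a Schur complement. Harmonicity gives
\begin{equation}\label{eq:trace}
 \langle\bar\Delta\res u,u'\rangle_{\bar\pi}=\cE(u,\cH u')=\langle\Delta u,\cH u'\rangle_\pi
 \qquad(u\in\R^V,\ u'\in\R^Z).
\end{equation}
Put $P=\cH\res\Delta^{-1}D^*$, which satisfies (i). By \eqref{eq:trace}, $\Pi=DP$ is the orthogonal projection of $L_2(\nu)$ onto $D\cH(\R^Z)$. Let $q\in(\max\{p,p'\},\infty)$ be given by $1/2-1/q=a/(2\alpha)$.

\smallskip
\paragraph{\bf The Riesz transform.}
The operator $\cR=D\Delta^{-1/2}$ is a contraction from $L_2(\pi)$ to $L_2(\nu)$. Following \cite{OSS,Wang}, we check that it has weak type $(1,1)$. Let $f\geq0$ and $\tau>\|f\|_1/4$; smaller $\tau$ are trivial, as $\nu(E)=1$. The functional
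\[
 \tfrac12\langle\Delta^{1/2}u,u\rangle_\pi-\langle f-\tau,u\rangle_\pi
\]
is coercive on $\{u\geq0\}$. Let $u$ be a minimizer, and put $f'=f-\Delta^{1/2}u$. Then $f'\leq\tau$, with equality on $\{u>0\}$.

The off-diagonal entries of $\Delta^{1/2}$ are nonpositive, because it is a positive multiple of $\int_0^\infty(I-e^{-s\Delta})s^{-3/2}\,ds$. So $f'\geq f\geq0$ on $\{u=0\}$. Also $\|f'\|_1=\|f\|_1$. Hence $\|f'\|_2^2\leq\tau\|f\|_1$ and $\pi(u>0)\leq\|f\|_1/\tau$. Since $\cR f=\cR f'+Du$ and $\nu(Du\neq0)\leq\pi_0(u>0)$, we get
\[
 \nu(|\cR f|>\tau)\leq2\|f\|_1/\tau.
\]
Marcinkiewicz interpolation and duality now give $\|\cR^*\|_{q\to q}\leq C$.

\smallskip
\paragraph{\bf Passing to the terminals.}
We have $\|\res u\|_q\leq2\|u\|_q$. By \eqref{eq:trace} and duality, $\|\bar\Delta\res u\|_q\leq\|\Delta u\|_q$. Together with the bound on imaginary powers in \eqref{eq:stein}, these estimates control the analytic family $\bar\Delta^z\res\Delta^{-z}$ on the lines $\operatorname{Re}z=0$ and $\operatorname{Re}z=1$. Stein's interpolation theorem \cite{SteinInt} gives $\|\bar\Delta^{1/2}\res\Delta^{-1/2}\|_{q\to q}\leq C$. Thus, for every $\phi\in\R^E$,
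\begin{equation}\label{eq:factor}
 \Pi\phi=D\cH\bar\Delta^{-1/2}f,
 \qquad
 f=\bar\Delta^{1/2}\res\Delta^{-1/2}\cR^*\phi,
 \qquad
 \|f\|_q\leq C\|\phi\|_q.
\end{equation}

\smallskip
\paragraph{\bf Entropy.}
For $z\in Z$ and $s>0$, let $k_s^z=\cH e^{-s\bar\Delta}(\one_z/\bar\pi(z))$. This is a positive probability density with respect to $\pi$. For $e=(x,y)$, put
\[
 I(e)=\int_0^\infty\sum_z\bar\pi(z)\frac{Dk_s^z(e)^2}{k_s^z(x)+k_s^z(y)}\,ds,
 \qquad
 I_*=\max_eI(e).
\]
By \eqref{eq:trace}, $\cE(k_s^z,\log k_s^z)$ is minus the derivative in $s$ of $\sum_{z'\in Z}\bar\pi(z')k_s^z(z')\log k_s^z(z')$. Since $(u-u')^2/(u+u')\leq(u-u')\log(u/u')$ for $u,u'>0$,
\begin{equation}\label{eq:entropy}
 \sum_e\nu_eI(e)\leq\sum_z\bar\pi(z)\log\frac4{\bar\pi(z)}\leq4L.
\end{equation}

The identity $\Pi=D\cH\bar\Delta^{-1}(D\cH)^*$ shows that the matrix entries of $\Pi$ are
\[
 2\nu_{e'}\int_0^\infty\sum_z\bar\pi(z)Dk_s^z(e)Dk_s^z(e')\,ds.
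\]
Let $N(e)$ be the $\ell_1$ norm of row $e$. We have $\sum_{e=(x,y)}\nu_e(k_s^z(x)+k_s^z(y))\leq1$, so Cauchy--Schwarz gives
\begin{equation}\label{eq:rows}
 \sum_e\nu_eN(e)\leq2\int_0^\infty\sum_z\bar\pi(z)\Big(\sum_e\nu_e|Dk_s^z(e)|\Big)^2ds
 \leq2\sum_e\nu_eI(e)\leq8L.
\end{equation}

\smallskip
\paragraph{\bf The $L_p$ norm.}
With $f$ as in \eqref{eq:factor}, let $f_s=s^{1/2}\bar\Delta e^{-s\bar\Delta}f$. Then $\bar\Delta^{-1/2}f$ is an absolute constant times $\int_0^\infty e^{-s\bar\Delta}f_s\,ds$. By Cauchy--Schwarz,
\[
 |\Pi\phi(e)|^2\leq CI(e)\big(\cH\Theta(x)+\cH\Theta(y)\big),
 \qquad
 \Theta=\int_0^\infty e^{-s\bar\Delta}(f_s^2)\,ds.
\]
For $\varphi\geq0$,
\[
 \langle\Theta,\varphi\rangle_{\bar\pi}\leq\Big\langle\int_0^\infty f_s^2\,ds,\ \sup_se^{-s\bar\Delta}\varphi\Big\rangle_{\bar\pi}.
\]
So \eqref{eq:stein} and duality give $\|\Theta\|_{q/2}\leq C\|f\|_q^2$. Hence $\|\Pi\|_{q\to q}\leq CI_*^{1/2}$. Interpolating with $\|\Pi\|_{2\to2}\leq1$, and using self-adjointness if $p<2$, we obtain $\|\Pi\|_{p\to p}\leq CI_*^\alpha$. For the given family $v$, this implies
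\begin{equation}\label{eq:average}
 \sum_e\nu_e\|(\Pi v)(e)\|_{L_p(\m)}\leq CI_*^\alpha.
\end{equation}

\smallskip
\paragraph{\bf Choosing the weights.}
Define
\[
 \Psi_e(\nu)=\frac{I(e)+N(e)}L+\frac{\|(\Pi v)(e)\|_{L_p(\m)}}{L^\alpha},
 \qquad
 \Psi_*=\max_e\Psi_e(\nu).
\]
Each $\Psi_e$ is continuous on strictly positive $\nu$. For $I(e)$, note that the summands are at most $\bar\pi(z)|Dk_s^z(e)|/w_e$, which decays exponentially in $s$, locally uniformly in $\nu$.

For a probability vector $\nu'$ on $E$, let $\nu$ be the average of $\nu'$ and the uniform distribution. By Kakutani's fixed-point theorem, some $\nu'$ is supported on the edges that maximize $\Psi_e(\nu)$. For this $\nu$, the estimates \eqref{eq:entropy}, \eqref{eq:rows} and \eqref{eq:average} give
\[
 \Psi_*\leq2\sum_e\nu_e\Psi_e(\nu)\leq24+C(I_*/L)^\alpha\leq24+C\Psi_*^\alpha.
\]
As $\alpha<1$, we conclude that $\Psi_*\leq C$. This gives (ii) and (iii).
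\end{proof}

\begin{thebibliography}{99}

\bibitem{AK} N. Alon and B. Klartag, \emph{Optimal compression of approximate inner products and dimension reduction}, FOCS 2017, 639--650.

\bibitem{Ball} K. Ball, \emph{Isometric embedding in $l_p$-spaces}, European J. Combin. \textbf{11} (1990), 305--311.

\bibitem{BC} B. Brinkman and M. Charikar, \emph{On the impossibility of dimension reduction in $\ell_1$}, J. ACM \textbf{52} (2005), 766--788.

\bibitem{CJLL} R. Chen, R. Jiang, B. Li, and H.-Q. Li, \emph{The Coulhon--Duong conjecture for the Riesz transform on complete Riemannian manifolds}, arXiv:2609.23503.

\bibitem{Cowling} M. G. Cowling, \emph{Harmonic analysis on semigroups}, Ann. of Math. \textbf{117} (1983), 267--283.

\bibitem{GGNS} O. Gurel-Gurevich, A. Nachmias, and S. Sachdeva, \emph{A tight bound on localization of electrical flows}, preprint, 2026.

\bibitem{Jain} V. Jain, \emph{The sharp dimension bound in the Johnson--Lindenstrauss lemma}, arXiv:2608.13782.

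\bibitem{JL} W. B. Johnson and J. Lindenstrauss, \emph{Extensions of Lipschitz mappings into a Hilbert space}, Contemp. Math. \textbf{26} (1984), 189--206.

\bibitem{KLMN} R. Krauthgamer, J. R. Lee, M. Mendel, and A. Naor, \emph{Measured descent: a new embedding method for finite metrics}, Geom. Funct. Anal. \textbf{15} (2005), 839--858.

\bibitem{LN} K. G. Larsen and J. Nelson, \emph{Optimality of the Johnson--Lindenstrauss lemma}, FOCS 2017, 633--638.

\bibitem{LP} G. Last and M. Penrose, \emph{Lectures on the Poisson process}, Cambridge University Press, 2017.

\bibitem{LMN} J. R. Lee, M. Mendel, and A. Naor, \emph{Metric structures in $L_1$: dimension, snowflakes, and average distortion}, European J. Combin. \textbf{26} (2005), 1180--1190.

\bibitem{LeeNaor} J. R. Lee and A. Naor, \emph{Extending Lipschitz functions via random metric partitions}, Invent. Math. \textbf{160} (2005), 59--95.

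\bibitem{Lewis} D. R. Lewis, \emph{Finite dimensional subspaces of $L_p$}, Studia Math. \textbf{63} (1978), 207--212.

\bibitem{Naor} A. Naor, \emph{Metric dimension reduction: a snapshot of the Ribe program}, Proc. ICM 2018, vol.~I, 759--837.

\bibitem{NR} A. Naor and K. Ren, \emph{A threshold phenomenon for embeddings of Euclidean snowflakes and impossibility of dimension reduction}, arXiv:2609.01079.

\bibitem{OAI} OpenAI, \emph{Subpolynomial dimension reduction in $L_p$}, preprint, September 2026, \texttt{github.com/openai/math}.

\bibitem{OSS} Y. Ouyang, D. Spector, and C. B. Stockdale, \emph{A dimension-free weak-type $(1,1)$ bound for the vector Riesz transform on $\R^n$}, arXiv:2608.18068.

\bibitem{Sch} G. Schechtman, \emph{Dimension reduction in $L_p$, $0<p<2$}, arXiv:1110.2148.

\bibitem{SteinInt} E. M. Stein, \emph{Interpolation of linear operators}, Trans. Amer. Math. Soc. \textbf{83} (1956), 482--492.

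\bibitem{Stein} E. M. Stein, \emph{Topics in harmonic analysis related to the Littlewood--Paley theory}, Ann. of Math. Studies 63, Princeton University Press, 1970.

\bibitem{Wang} Z. Wang, \emph{Endpoint Riesz transforms on normalized graphs}, arXiv:2609.28531.

\end{thebibliography}

\end{document}
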